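# Robust Exponential Mixing by Periodic Stirring of an Ideal Fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that three rigid rods, moved periodically through a circular tank of ideal fluid, can mix all of the fluid exponentially fast. The velocity is the potential flow generated by the rods, so it is smooth and solves the Euler equations with no body force. The period map has the Bernoulli property. Exponential mixing survives every sufficiently small error in the motion of the rods, even errors which change from one period to the next. The proof has two parts. We show that Arnold's Cat Map, blown up to a map of a disc with three holes, mixes robustly. We then show that rod motions can approximate this map. We close with the obstacles to treating fixed domains and viscous fluids.

## 1 Introduction

A time-periodic incompressible flow in two dimensions is described by its period map, which preserves area. Such maps can be chaotic even when the flow is simple [Are84]. For a mixing device the questions are whether the chaos fills the whole fluid, and how quickly it mixes. A single elliptic island spoils both answers.

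Arnold's Cat Map is the ideal case. It mixes exponentially, as do its small area-preserving perturbations, but it is not the period map of any flow on the torus. Non-monotonic shears bring the model closer to a fluid. Myers Hill, Sturman and Wilson [MSW21a] proved the Bernoulli property for a family of piecewise linear shear maps, and exponential mixing is known for certain pairs of piecewise linear shears [MSW21b, ELM25]. These are listed in [LM26] as the only known time-periodic Lipschitz exponential mixers of the torus. Their proofs depend on the corners in the velocity profile, and [MSW21a] identifies smooth, more realistic flows as the harder next step.

Less is known for smooth flows. Katok [Kat79] constructed smooth Bernoulli maps of surfaces, but his slowing-down procedure creates neutral fixed points and leads to polynomial mixing rates [PSS20]. Smooth exponential mixers are available if periodicity is replaced by randomness [BCG23], or in three dimensions [JZ26]. In all of these examples the velocity is prescribed, and is not required to obey an equation of motion.

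A different approach starts from the stirrers. Boyland, Aref and Stremler [BAS00] observed that three rods moving in a pseudo-Anosov braid force positive topological entropy, whatever the fluid. This applies in particular to the time-periodic potential flows of an ideal fluid [FCB03, Boy05]. Topology does not, however, exclude islands, or even show that the chaotic set has positive area.

Here we prove that in this classical model, with three thin rigid rods in a circular tank, an open set of periodic protocols mixes the entire fluid exponentially. To our knowledge this is the first time-periodic solution of the unforced two-dimensional Euler equations proved to be mixing.

Our reference map is not new. It comes from Katok's quotient of the torus [Kat79], with the singular points blown up as in Przytycki [Prz82] and Berger and Turaev [BT19]. The latter proved that positive Lyapunov exponents persist under perturbations which preserve the bounding curves, and a related surgery is used in [JZ26]. We use the fact that a solid boundary is preserved automatically. What we add is the persistence of exponential mixing, using a norm in the style of Demers and Liverani [DL08], and the realisation of the map by rigid rods. The realisation uses the Lie bracket method of control theory; see [AC09, AK26] for control of diffeomorphisms and [GH10] for Lagrangian control of an ideal fluid by inflow and outflow.

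Section 2 states the result and section 3 outlines the proof. Section 4 treats perturbations of the Cat Map, and section 5 shows that rod motions produce such perturbations. Section 6 contains final remarks. The expansions for thin rods are derived in the appendix, section 7.

## 2 Statement of Results

Identify the plane with $\mathbb C$ and take the unit disc $\mathbb D$ as the tank. The rods are discs of radius $a$ with centres $q=(q_1,q_2,q_3)$. Let $Q$ be the set of $q$ for which the closed rods are disjoint and lie in $\mathbb D$. The fluid fills the compact region $\Omega_q$ bounded by the wall $\Gamma_0$ and the rod boundaries $\Gamma_1,\Gamma_2,\Gamma_3$.

A *protocol* is a $C^1$ path $q(t)$ in $Q$. It generates the velocity $u=\nabla\varphi$, where

$$\Delta\varphi=0\ \text{ in }\Omega_{q(t)},\qquad \partial_n\varphi=\dot q_j\cdot n\ \text{ on }\Gamma_j\ (j=1,2,3),\qquad \partial_n\varphi=0\ \text{ on }\Gamma_0 .$$

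For a smooth protocol, $u$ is a smooth solution of the Euler equations with pressure $-\partial_t\varphi-\frac12|u|^2$. By Kelvin's theorem it is the flow which the rods create in a fluid started from rest. Write $\Phi_t:\Omega_{q(0)}\to\Omega_{q(t)}$ for the particle map, and $|\Omega|=\pi(1-3a^2)$ for the area of the fluid.

**Theorem 1.** *For every sufficiently small $a>0$ there are a real-analytic protocol $q^*$ of period 1 and constants $\varepsilon,\gamma,C>0$ with the following property. Let $q$ be any protocol, periodic or not, with*

$$\sup_{t\ge0}\big(|q-q^*|+|\dot q-\dot q^*|\big)<\varepsilon .$$

*Then for all $f,g\in C^1(\overline{\mathbb D})$ and $t\geq0$,*

$$\left|\int_{\Omega_{q(0)}} f\,(g\circ\Phi_t)-\frac1{|\Omega|}\int_{\Omega_{q(0)}}f\int_{\Omega_{q(t)}}g\,\right|\le Ce^{-\gamma t}\|f\|_{C^1}\|g\|_{C^1}. \tag{1}$$

*If $q$ has period 1, then $\Phi_1$ has non-zero Lyapunov exponents almost everywhere and has the Bernoulli property.*

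In particular, no small periodic change to the protocol can create an island.

## 3 Proof Outline

Let $\Sigma\subset\mathbb T^2$ be the four fixed points of $z\mapsto-z$, and let $r(z)$ be the distance from $z$ to $\Sigma$. Take polar coordinates $(r,\vartheta)$ about a point of $\Sigma$. On $\mathbb T^2/\pm$ the functions $\theta=2\vartheta$ and $s=r^2/4$ are coordinates in which the area form is $ds\wedge d\theta$. Adding the circle $s=0$ at each of the four points gives a sphere with four holes, $M$.

A matrix in $\mathrm{SL}(2,\mathbb Z)$ congruent to $I$ mod 2 fixes each point of $\Sigma$. Near $\partial M$ it acts by $(\theta,s)\mapsto(\beta(\theta),s/\beta'(\theta))$, where $\beta$ is a Möbius map of the circle. It therefore defines a smooth area-preserving diffeomorphism of $M$. We use

$$S=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad T=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad A_0=ST^{-1}S^{-1}T=\begin{pmatrix}13&8\\8&5\end{pmatrix}=\begin{pmatrix}2&1\\1&1\end{pmatrix}^3 .$$

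Call an area-preserving homeomorphism $h$ of $\mathbb T^2$ *tame* if it fixes each point of $\Sigma$, is a $C^2$ diffeomorphism elsewhere, and satisfies

$$\|Dh-I\|\le\tfrac1{10},\qquad \|D^2h\|\le 1/r .$$

Let $\Omega$ be $M$ or a fluid region, with coordinates $(\theta,s)$ near $\partial\Omega=\{s=0\}$. Extend $s$ to a positive function on the interior. Let $\mathcal D$ be the group of smooth diffeomorphisms of $\Omega$ which preserve area, orientation and each boundary circle. Give the interior a metric equal to $d\theta^2+ds^2/s^2$ near the boundary. We say that maps or vector fields converge *cylindrically* if they converge uniformly, with all derivatives, in this metric.

Near the boundary an element of $\mathcal D$ has the form $(\theta,\log s)\mapsto(\alpha,\log s+\beta)$, with $\alpha,\beta$ smooth up to $s=0$. It follows that cylindrical convergence makes $\mathcal D$ a topological group, and that it is implied by convergence in $C^\infty(\Omega)$. On $M$, the pair $(\theta,\log s)$ are log-polar coordinates about $\Sigma$. Hence:

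> There is an open neighbourhood $\mathcal U$ of the identity in $\mathcal D$ whose elements lift to tame maps of $\mathbb T^2$.

The scheme has two steps.

- **(P)** For a suitable power $A=A_0^N$, every composition of maps $hA$ with $h$ tame mixes exponentially (Proposition 1).
- **(R)** After a suitable identification of the fluid region with $M$, the map $A_0$ is a cylindrical limit of period maps of rod protocols (Proposition 2).

The Bernoulli property will come from the following form of a theorem in [KS86].

**Theorem 2 (Katok and Strelcyn).** *Let $F$ be an area-preserving homeomorphism of $\mathbb T^2$ which is a $C^2$ diffeomorphism off the invariant finite set $\Sigma$. Suppose that $DF^{\pm1}$ are bounded, $\|D^2F^{\pm1}\|\le C/r$, and the Lyapunov exponents are non-zero almost everywhere. If $F$ is mixing, then it is Bernoulli.*

We also use two standard facts.

- *Moser's theorem with boundary* [Ban74]. Two area forms of equal total area on $\Omega$ are related by a diffeomorphism which fixes $\partial\Omega$ pointwise. It depends smoothly on parameters and is the identity when the forms agree.
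- *Braids and mapping classes* [FM12, Chapter 9]. Every element of $\mathcal D$ is isotopic to the map induced by some pure braid of the rods, if the boundary circles may move along themselves during the isotopy. When $a$ is small, every pure braid is represented by a loop in $Q$.

## 4 Perturbation from Arnold's Cat Map

**Proposition 1.** *There are $N$ and $C$ such that, with $A=A_0^N$ and any tame $h_1,h_2,\dots$, the maps $F_n=h_nA\cdots h_1A$ satisfy*

$$\left|\int\psi\,(\phi\circ F_n)-\int\psi\int\phi\,\right|\le C2^{-n}\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}.$$

*For tame $h$, the map $hA$ has non-zero Lyapunov exponents almost everywhere and is Bernoulli.*

### 4.1 Establishing a contracting norm

Regard functions on $\mathbb T^2$ as periodic functions on the plane. Take orthonormal coordinates $(x,y)$ in which $A=\mathrm{diag}(\lambda,\lambda^{-1})$, where $\lambda=(9+4\sqrt5)^N$. The coordinates do not depend on $N$, and neither do the constants $C$ in this subsection.

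Let $I$ be an interval of length $\ell\le1$. A *curve* over $I$ is a $C^2$ function $w$ with $|w'|\le1$ and $|w''|\le1/\ell$. A *density* is a Lipschitz function $\rho$ with $|\rho|\le1$ and $|\rho'|\le1/\ell$. For continuous $\phi$ put

$$\langle\phi;w,\rho\rangle=\int_I\phi(x,w(x))\rho(x)\,dx .$$

Let $\|\phi\|$ be the least $K$ such that, for all intervals, curves and densities,

$$|\langle\phi;w,\rho\rangle|\le K\ell^{3/4}, \tag{2}$$

$$|\langle\phi;w_1,\rho\rangle-\langle\phi;w_2,\rho\rangle|\le K\ell^{1/2}\|w_1-w_2\|_\infty^{1/4}. \tag{3}$$

Define $\|\phi\|'\le\|\phi\|$ in the same way, using only curves with $|w'|\le\frac12$. We have

$$\|\phi\|\le C\|\phi\|_{\rm Lip},\qquad \Big|\int\phi\psi\Big|\le C\|\phi\|'\,\|\psi\|_{\rm Lip}, \tag{4}$$

the second by a partition of unity and integration along horizontal segments.

Restrictions of curves and densities to subintervals are again curves and densities. So if the bounds on $\ell$, $w''$, $\rho$ and $\rho'$ hold only up to a constant factor, subdivision gives (2) and (3) with $K=C\|\phi\|$.

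If a density also satisfies $|\rho|\le\tau\le1$, cut $I$ into $\lceil1/\tau\rceil$ equal parts. On each part $\rho/\tau$ is a density, so

$$|\langle\phi;w,\rho\rangle|\le2\|\phi\|(\tau\ell)^{3/4}. \tag{5}$$

The same holds for $\|\cdot\|'$ when $|w'|\le\frac12$.

**Lemma 1.** *If $h$ is tame then $\|\phi\circ h\|'\le C\|\phi\|$.*

*Proof.* Take curves of slope at most $\frac12$. Suppose first that their graphs stay at distance at least $\ell$ from $\Sigma$. Write $h(x,w(x))=(X(x),Y(x))$. Then

$$|X'-1|\le\tfrac18,\qquad |Y'|\le\tfrac58,\qquad |X''|+|Y''|\le C/\ell .$$

Changing variables gives $\langle\phi\circ h;w,\rho\rangle=\langle\phi;\tilde w,\tilde\rho\rangle$ over $X(I)$, where $\tilde w=Y\circ X^{-1}$ and $\tilde\rho=(\rho/X')\circ X^{-1}$. Here $|\tilde w'|\le1$ and the other bounds hold up to constants. This proves (2).

For (3), let $\delta=\|w_1-w_2\|_\infty$. We may assume that $\delta/\ell$ is smaller than a fixed constant, since otherwise (3) follows from (2). The functions $X_1-X_2$ and $Y_1-Y_2$ are bounded by $C\delta$. Interpolating with the bound on second derivatives gives $|X_1'-X_2'|\le C(\delta/\ell)^{1/2}$.

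The intervals $X_1(I)$ and $X_2(I)$ differ by end pieces of length at most $C\delta$. On their intersection,

$$|\tilde w_1-\tilde w_2|\le C\delta,\qquad|\tilde\rho_1-\tilde\rho_2|\le C(\delta/\ell)^{1/2}.$$

Apply (2) to the end pieces, (3) to the change of curve and (5) to the change of density. The total is at most

$$C\|\phi\|\left(\delta^{3/4}+\ell^{1/2}\delta^{1/4}+\ell^{3/4}(\delta/\ell)^{3/8}\right)\le C\|\phi\|\,\ell^{1/2}\delta^{1/4}.$$

In general, only boundedly many lifts of points of $\Sigma$ lie within distance $\ell$ of the graphs. Let $Z$ be the set of their $x$-coordinates. Divide $I\setminus Z$ into intervals $I_i$ with $|I_i|\le\operatorname{dist}(I_i,Z)$, using boundedly many intervals of each dyadic length. The first case applies to every $I_i$. Since $\sum|I_i|^{3/4}\le C\ell^{3/4}$ and $\sum|I_i|^{1/2}\le C\ell^{1/2}$, summing completes the proof. ∎

**Lemma 2.** *If $\int\phi=0$ then $\|\phi\circ A\|\le C\lambda^{-1/48}\|\phi\|'$.*

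*Proof.* Normalise $\|\phi\|'=1$ and put $L=\lambda\ell$. We have

$$\langle\phi\circ A;w,\rho\rangle=\lambda^{-1}\int_{\lambda I}\phi(x,\tilde w(x))\tilde\rho(x)\,dx,\qquad \tilde w(x)=\lambda^{-1}w(x/\lambda),\quad\tilde\rho(x)=\rho(x/\lambda).$$

Cut $\lambda I$ into $\lceil L\rceil$ equal pieces. On each, $\tilde w$ is a curve of slope at most $\lambda^{-2}$ and $\tilde\rho$ is a density. Distances between curves are divided by $\lambda$, so (3) holds with $K=2\lambda^{-1/4}$.

For (2) there are three cases. If $L\le1$ the bound is $\lambda^{-1/4}\ell^{3/4}$. If $1<L\le\lambda^{1/2}$ it is $2\ell\le2\lambda^{-1/8}\ell^{3/4}$.

Suppose that $L>\lambda^{1/2}$. By (3), replacing $\tilde w$ by a constant $y_0$ changes the integral over each piece by at most $\lambda^{-1/4}$. Next replace $\phi$ by its convolution $\phi_\sigma$ with a fixed smooth mollifier scaled to size $\sigma$. By (2), (3) and (5), translating a piece by at most $\sigma$ changes its integral by at most $C\sigma^{1/4}$, so this replacement costs $C\sigma^{1/4}$ per piece.

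By (4), the Fourier coefficient of $\phi_\sigma$ at $k\in\mathbb Z^2\setminus\{0\}$ is at most $C|k|(\sigma|k|)^{-5}$. The coefficient at $0$ vanishes. The $x$-axis has quadratic irrational slope, so the $x$-component of $k$ has size at least $1/(C|k|)$. Integrating by parts, the integral of the $k$-th mode against $\tilde\rho$ along $y=y_0$ is at most $C|k|$. Summing over $k$,

$$\Big|\int_{\lambda I}\phi_\sigma(x,y_0)\tilde\rho(x)\,dx\Big|\le C\sigma^{-5}.$$

Altogether $|\langle\phi\circ A;w,\rho\rangle|\le C\ell\,(\lambda^{-1/4}+\sigma^{1/4}+\sigma^{-5}/L)$. Take $\sigma=\lambda^{-1/12}$. ∎

### 4.2 Establishing exponential mixing and the Bernoulli property

*Proof of Proposition 1.* By Lemmas 1 and 2 we can choose $N$ so that $\|\phi\circ hA\|\le\frac12\|\phi\|$ for every tame $h$ and every $\phi$ of mean zero. Composition preserves the mean, so this can be iterated, and (4) gives the correlation bound.

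The derivative of $hA$ preserves the cone $|dy|\le|dx|$ and expands $|dx|$ there by at least $\lambda/2$. The Lyapunov exponents are therefore non-zero, and Theorem 2 applies. ∎

## 5 Approximation by Rod Motions

Fix $q^0=(0,\frac12,-\frac12)$ and $\Omega=\Omega_{q^0}$. The velocity is linear in $\dot q$. So the particle map along a piecewise smooth path in $Q$ does not depend on its parametrisation, and reversing the path inverts it. We call this map the *transport* along the path. The transports around loops at $q^0$, which we call *stirring maps*, form a subgroup of $\mathcal D$. Let $G$ be its cylindrical closure.

**Proposition 2.** *For small $a$ there is a diffeomorphism $M\to\Omega$, scaling area by a constant, under which $A_0\in G$.*

### 5.1 Establishing a supply of vector fields

Write $X_H=(\partial_yH,-\partial_xH)$ in Cartesian coordinates, and $\{H,K\}=X_HK$. Let $\mathfrak h$ be the Lie algebra of smooth functions on $\Omega$ which are constant on each boundary circle. Every smooth area-preserving field tangent to $\partial\Omega$ is $X_H$ for some $H\in\mathfrak h$. Brackets in $\mathfrak h$ vanish on $\partial\Omega$ and have integral zero. Define

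$$\mathfrak g=\{H\in\mathfrak h:\ \exp(tX_H)\in G\text{ for all }t\}.$$

The usual product formulas for flows converge in $C^\infty(\Omega)$. They show that $\mathfrak g$ is a Lie algebra, and that the flow of any smooth path in $\mathfrak g$ lies in $G$. Moreover $\mathfrak g$ contains the constants, is invariant under composition with elements of $G$, and is closed in $\mathfrak h$ under cylindrical convergence of the fields $X_H$. Loops at another configuration $q$ define an algebra $\mathfrak g_q$, which any transport identifies with $\mathfrak g$.

Let $\psi_1,\psi_2$ be the stream functions for moving rod $j$ with velocities $1$ and $i$, and put $\Psi=\psi_2+i\psi_1$. The stream function for velocity $v$ is $\operatorname{Im}(v\Psi)$. Moving rod $j$ around a square of side $\epsilon$ gives the transport $\mathrm{id}\pm\epsilon^2X_R+O(\epsilon^3)$, where

$$R=R_j=\partial_1\psi_2-\partial_2\psi_1+\{\psi_1,\psi_2\}. \tag{6}$$

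Here $\partial_1,\partial_2$ differentiate in the two components of $q_j$. By the product formula, $R_j\in\mathfrak g_q$. The following expansions are proved in the appendix.

**Lemma 3.** *Let $q$ range over a compact set of triples of distinct points of $\mathbb D$, and put $p=q_j$. As $a\to0$ the following hold uniformly in $q$, with limits taken modulo additive constants.*

(a) *On $\Omega_q$, $\ |\Psi_z|+|\Psi_{\bar z}|\le a^2|z-p|^{-2}+Ca^2$.*

(b) *In the variable $\zeta=(z-q_k)/a$, we have $a^{-1}\Psi\to-\delta_{jk}/\zeta$ and $R_j\to\delta_{jk}|\zeta|^{-4}$ in $C^\infty(1\le|\zeta|\le3)$.*

(c) *In $C^\infty$ on compact subsets of $\overline{\mathbb D}\setminus\{q_1,q_2,q_3\}$,*

$$a^{-2}\Psi\to D_p=-\frac1{z-p}+\frac{\bar z}{1-p\bar z},\qquad a^{-4}R_j\to R^0_p=\frac1{|z-p|^4}-\frac1{|1-p\bar z|^4}+\frac{4\operatorname{Re}(pD_p)}{(1-|p|^2)^3}.$$

For a compact region $V$ in the variable $z$ or $\zeta$, define the *limit algebra* on $V$ to consist of the smooth functions whose $C^m(V)$ distance from $\mathfrak g$ tends to zero with $a$, for every $m$. It is a closed Lie algebra. We identify some of its elements in two regions, writing $(\varrho,\theta)$ for polar coordinates.

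*Away from the rods.* Let $V=\{z\in\overline{\mathbb D}:|z-q^0_k|\ge\frac1{10}\text{ for all }k\}$. Move rod 1 along the segment from $0$ to $p$, with $|p|\le\frac1{20}$. By Lemma 3(c) the transport tends to the identity on $V$, so the limit algebra contains $R^0_p$. Expanding in $p$,

$$R_p^0=(\varrho^{-4}-1)\big(1+4\operatorname{Re}(p/z)\big)+O(|p|^2).$$

The limit algebra therefore contains

$$\varrho^{-4}-1,\qquad(\varrho^{-5}-\varrho^{-1})\cos\theta,\qquad(\varrho^{-5}-\varrho^{-1})\sin\theta. \tag{7}$$

*Near rod $j$.* Let $V=\{1\le|\zeta|\le2\}$. Displace the rod by $atv$, with $t$ small. By Lemma 3(b), the transport seen from the rod converges to the time-$t$ flow of the Hamiltonian $\operatorname{Im}(v(\bar\zeta-1/\zeta))$. So the limit algebra contains the composition of $|\zeta|^{-4}$ with this flow. Differentiating at $t=0$, it contains

$$\varrho^{-4},\qquad(\varrho^{-5}-\varrho^{-7})\cos\theta,\qquad(\varrho^{-5}-\varrho^{-7})\sin\theta. \tag{8}$$

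The same holds for $\mathfrak g_q$, uniformly over $|q_k-q_k^0|\le\frac15$, $k=1,2,3$.

### 5.2 Establishing control of pairs of particles

**Lemma 4.** *For small $a$, finitely many fields $X_H$ with $H\in\mathfrak g$ span the tangent space at every interior point, uniformly in the cylindrical metric.*

*Proof.* In each of (7) and (8), the first function generates a nowhere vanishing angular field. The radial components of the other two fields are multiples of $\sin\theta$ and $\cos\theta$. Their common coefficient vanishes only on the boundary circle $\varrho=1$, and does so to first order. So the three fields span uniformly in the cylindrical metric.

Elements of $\mathfrak g$ which are $C^2$-close to these functions are also constant on that circle. Their radial components, divided by the distance to the circle, are then uniformly close to those of the model, so they span too. This covers all points at distance at least $\frac1{10}$ from the rod centres, and all points at distance at most $2a$ from one.

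Suppose that $2a<|z-q_j^0|<\frac1{10}$. Move rod $j$ at unit speed, always heading towards the particle which started at $z$. By Lemma 3(a) the particle has speed at most $\frac12$ while its distance from $q_j$ exceeds $2a$. The distance therefore falls to $2a$ before the rod has moved by $\frac15$. The fields of $\mathfrak g_q$ span at the new position, so those of $\mathfrak g$ span at $z$.

Collars of the boundary have been treated uniformly, and compactness deals with the rest. ∎

Let $X_1,\dots,X_m$ be these fields, and put $g_t=\exp(t_1X_1)\cdots\exp(t_mX_m)\in G$. For small $t$, the map $t\mapsto g_t(z)$ is a submersion, uniformly in $z$. Choose $t$ at random, with a smooth density supported in $|t|<\epsilon$. Then $g_t(z)$ has a smooth density $k_\epsilon(z,\cdot)$ with respect to cylindrical area. It is supported within bounded distance of $z$, and for fixed $\epsilon$ its derivatives are bounded uniformly in $z$.

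Lemma 4 also shows that the only $G$-invariant functions in $L^2(\Omega)$ are constants.

**Lemma 5.** *For small $a$ and any distinct interior points $z,w$, the pairs $(X_H(z),X_H(w))$ with $H\in\mathfrak g$ span $\mathbb R^4$.*

*Proof.* Put $U_\delta=\{|z|\le1-\delta,\ |z-q_k^0|\ge\delta\text{ for all }k\}$. We first show that the limit algebra on $U_{1/10}$ contains all polynomials.

Complexify it. Bracketing with $\varrho^{-4}$ multiplies $b(\varrho)e^{\pm i\theta}$ by a non-zero constant times $\varrho^{-6}$. Polynomials in $\varrho^{-6}$ are dense in $C^\infty[\frac1{10},\frac9{10}]$. So by (7) the algebra contains $b(\varrho)e^{\pm i\theta}$ for every smooth $b$. The bracket of $e^{\pm i\theta}$ with $b(\varrho)e^{in\theta}$ is a non-zero multiple of $\varrho^{-1}b'(\varrho)e^{i(n\pm1)\theta}$. Hence every Fourier mode occurs with every radial profile, which proves the claim.

Next we prove the lemma for $z,w\in U_{1/8}$. If it fails along a sequence $a_n\to0$, there are distinct $z_n,w_n\in U_{1/8}$ and non-zero functionals

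$$H\mapsto dH(z_n)\xi_n+dH(w_n)\eta_n$$

which annihilate $\mathfrak g$. Normalise them by $|\xi_n+\eta_n|+|z_n-w_n||\eta_n|=1$. They are then uniformly bounded on $C^2(U_{1/10})$. Along a subsequence they converge on smooth functions, either to $dH(z)\xi+dH(w)\eta$ with $z\ne w$, or to $dH(z)\xi+d^2H(z)(e,\eta)$ with $|e|=1$. In both cases $(\xi,\eta)\ne0$. The limit annihilates all polynomials, which is impossible.

Finally let $z,w$ be arbitrary. The conclusion is $G$-invariant, so it suffices to find an element of $G$ which sends both points into $U_{1/8}$. Let $\rho_1,\rho_2\in L^2$ be the densities of $g_t(z)$ and $g_t(w)$ with respect to ordinary area.

Consider the closed convex hull of the $G$-orbit of $(\rho_1,\rho_2)$ in $L^2\oplus L^2$. Its element of least norm is $G$-invariant, and so is the pair of uniform densities. There is therefore a random $g\in G$ for which $g(z)$ and $g(w)$ are each as close to uniformly distributed as we please. The set $U_{1/8}$ has more than half of the area of $\Omega$, so with positive probability it contains both. ∎

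### 5.3 Establishing control on the boundary

Let $\mathfrak l$ be the $C^\infty$ closure of $\{X_H|_{\partial\Omega}:H\in\mathfrak g\}$. It is a Lie algebra. It is invariant under stirring maps, and under the flows of its own elements.

**Lemma 6.** *For small $a$ there is an angle coordinate $\theta$ on each $\Gamma_k$ such that $\mathfrak l=\mathfrak l_0\oplus\dots\oplus\mathfrak l_3$. Each $\mathfrak l_k$ is either the algebra of all smooth fields on $\Gamma_k$, or the Möbius algebra spanned by $\partial_\theta$, $\cos\theta\,\partial_\theta$ and $\sin\theta\,\partial_\theta$.*

*Proof.* Take $H=R_1+\kappa R_2+\kappa^2R_3$ at $q^0$, with $\kappa>0$ small and then $a$ small. By Lemma 3, the angular velocity of $X_H$ has size $4\kappa^{j-1}a^{-2}(1+o(1))$ on $\Gamma_j$ for $j\geq1$, and $4a^4(1+O(\kappa)+o(1))$ on $\Gamma_0$. We can therefore choose coordinates $\theta$, $C^1$-close to the geometric angles, in which $X_H=\omega_k\partial_\theta$ on $\Gamma_k$ with constants

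$$0<|\omega_0|<|\omega_3|<|\omega_2|<|\omega_1| .$$

Write $e_n=e^{in\theta}\partial_\theta$. By (7) and (8), for each $k$ some $Y\in\mathfrak l$ has a non-zero $e_1$ coefficient on $\Gamma_k$.

Start with $k=0$, and average $e^{\pm i\omega_0t}\exp(tX_H)_*Y$ over $t\in\mathbb R$. No other $\omega_k$ has $\omega_0$ as an integer multiple, so the averages isolate the modes $e_{\pm1}$ on $\Gamma_0$. Thus $\mathfrak l$ contains the Möbius algebra of $\Gamma_0$, extended by zero to the other circles. In particular it contains the rotation of $\Gamma_0$ alone.

Averaging over that rotation, the complexification of $\mathfrak l$ contains each Fourier component on $\Gamma_0$ of each of its elements. So $\mathfrak l$ splits off a summand $\mathfrak l_0$, which is the closed span of the modes it contains. The relations $[e_{\pm1},e_n]=i(n\mp1)e_{n\pm1}$ show that one mode with $|n|\ge2$ generates all the others.

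Subtract the components on $\Gamma_0$, and repeat the argument for $\Gamma_3$, $\Gamma_2$ and $\Gamma_1$ in that order. ∎

Let $\mathcal L_k$ be the group of all orientation-preserving diffeomorphisms of $\Gamma_k$ in the first case, and the Möbius group in the second. Let $\mathcal D_{\mathcal L}$ consist of the elements of $\mathcal D$ which restrict to an element of $\mathcal L_k$ on every $\Gamma_k$. An orientation-preserving circle diffeomorphism which preserves the Möbius algebra is a Möbius map. Hence all stirring maps lie in $\mathcal D_{\mathcal L}$.

### 5.4 Establishing control in the interior

Write $C_c^\infty$ for the smooth functions with compact support in the interior of $\Omega$.

**Lemma 7.** *For each $K\in C_c^\infty$ there are $K_n\in\mathfrak g$ such that $s^{1/2}\nabla^m(K_n-K)\to0$ uniformly for every $m$, where derivatives are measured in the cylindrical metric.*

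*Proof.* We first show, in the manner of Schur's lemma, that $\mathfrak g$ is dense in $L^2(\Omega)$. The orthogonal projection $\Pi$ onto its closure commutes with $G$. Its distribution kernel is therefore annihilated by $X_H\oplus X_H$ for every $H\in\mathfrak g$. By Lemma 5, the kernel is a constant $c$ on the connected set of pairs of distinct interior points.

The operator $f\mapsto\Pi f-c\int f$ is bounded and has kernel supported on the diagonal, so it is multiplication by a function. That function is $G$-invariant, and hence is a constant $c'$. Since $\Pi$ fixes the constants and also a non-constant function, we get $c'=1$ and $c=0$. Thus $\Pi=I$.

Now let $P_\epsilon f$ be the average of $f\circ g_t$, with $t$ random as in section 5.2. The operator $P_\epsilon$ preserves $\mathfrak g$, because its Riemann sums converge in $C^\infty(\Omega)$. Ordinary area is comparable to $s$ times cylindrical area, so the bounds on $k_\epsilon$ give

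$$|\nabla^mP_\epsilon f|\le C_{m,\epsilon}\,s^{-1/2}\|f\|_{L^2}.$$

Also $P_\epsilon K\to K$ in $C_c^\infty$ as $\epsilon\to0$. Take $K_n=P_{\epsilon_n}f_n$, with $\epsilon_n\to0$ and with $f_n\in\mathfrak g$ converging to $K$ sufficiently fast in $L^2$. ∎

This gives no control at the boundary. We recover it by bracketing with elements which vanish there to high order.

**Lemma 8.** *Every $K\in C_c^\infty$ with $\int K=0$ belongs to $\mathfrak g$.*

*Proof.* For $H_1,\dots,H_5\in\mathfrak g$ consider

$$W=\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,X_{H_{\sigma(1)}}X_{H_{\sigma(2)}}X_{H_{\sigma(3)}}X_{H_{\sigma(4)}}H_5\in\mathfrak g .$$

On $\partial\Omega$, the field $X_W$ is the corresponding alternating sum of iterated brackets of fields on a circle. This sum vanishes, by a classical identity. Indeed, each term contains four derivatives in total, whereas a non-zero alternating expression in four functions of one variable needs at least $0+1+2+3$. Since $W$ also vanishes on $\partial\Omega$, we have $W=O(s^2)$.

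In the plane the same expression does not vanish. If $X_{H_1},\dots,X_{H_4}$ are locally $\partial_x,\partial_y,x\partial_y,y\partial_x$, then $W=-2\partial_x\partial_yH_5$. By Lemma 7, the elements of $\mathfrak g$ which are $O(s^2)$ therefore approximate any given jet at any interior point. The bracket of two of them is $O(s^3)$. So the fields $X_H$, with $H\in\mathfrak g$ and $H=O(s^3)$, span the tangent space at every interior point.

Take such an $H$, take $K'\in C_c^\infty$, and let $K_n'$ be given by Lemma 7. The cylindrical derivatives of $X_H$ are $O(s^2)$. So those of $\{H,K_n'-K'\}$ are at most $o(1)\,s^{3/2}$. The cylindrical $C^m$ norm of a field $X_E$ is bounded by the cylindrical $C^{m+1}$ norm of $E/s$. Hence the fields of $\{H,K_n'\}\in\mathfrak g$ converge cylindrically, and $\{H,K'\}\in\mathfrak g$.

Finally, $K$ is the divergence of a field compactly supported in the interior. Write that field as a finite sum $\sum K_iX_{H_i}$, with $K_i\in C_c^\infty$ and with $H_i\in\mathfrak g$ of order $s^3$. Then $K=\sum\{H_i,K_i\}\in\mathfrak g$. ∎

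**Lemma 9.** *The algebra $\mathfrak g$ contains*

$$\mathfrak n=\Big\{H\in\mathfrak h:\ H|_{\partial\Omega}=0,\ \ \int H=0,\ \ X_H|_{\partial\Omega}\in\mathfrak l\Big\}.$$

*Proof.* Let $H\in\mathfrak n$. By Lemma 6, sums of brackets are dense in $\mathfrak l$. So there are sums of brackets $H_n\in\mathfrak g$ with $X_{H_n}\to X_H$ on $\partial\Omega$. The difference $E_n=H-H_n$ has integral zero, and near the boundary $E_n=s\,b_n(\theta)+O(s^2)$ with $b_n\to0$ in $C^\infty$.

Let $\chi$ be a cut-off equal to 1 near 0, and put $\chi_n=\chi(s/\sigma_n)$. If $\sigma_n\to0$ fast enough, the field of $\chi_nE_n$ tends to zero cylindrically. The function $(1-\chi_n)E_n$ is compactly supported and its integral tends to zero. By Lemma 8 it lies in $\mathfrak g$ once a multiple of a fixed bump function is subtracted, and this multiple tends to zero. Thus $X_H$ is a cylindrical limit of fields from $\mathfrak g$. ∎

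### 5.5 Establishing the approximation

An element of $\mathfrak h$ may take different values on the four boundary circles, and Lemma 9 does not control these values. They cancel in a commutator, which is the reason for our choice of $A_0$.

*Proof of Proposition 2.* By Moser's theorem we can identify $M$ with $\Omega$, scaling area by a constant, so that the boundary angles of $M$ agree up to sign with those of Lemma 6. Then $S,T\in\mathcal D_{\mathcal L}$.

Let $\mathcal N$ be the group generated by the flows of smooth paths in $\mathfrak n$. It lies in $G$ by Lemma 9. It is normal in $\mathcal D_{\mathcal L}$, because $\mathcal D_{\mathcal L}$ preserves $\mathfrak n$.

We claim that any $g\in\mathcal D_{\mathcal L}$ isotopic to the identity is central modulo $\mathcal N$. The Möbius group and the group of orientation-preserving circle diffeomorphisms both deformation retract onto the rotations. So an isotopy $g_t$ from the identity to $g$ can be modified in a collar until its boundary values lie in the groups $\mathcal L_k$. By Moser's theorem it can also be made area-preserving. It is then generated by functions $H_t\in\mathfrak h$ with $X_{H_t}|_{\partial\Omega}\in\mathfrak l$.

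For $k\in\mathcal D_{\mathcal L}$, the isotopy $g_t^{-1}kg_tk^{-1}$ is generated by $(H_t\circ k^{-1}-H_t)\circ g_t$. This function vanishes on $\partial\Omega$, has integral zero, and has boundary field in $\mathfrak l$. It lies in $\mathfrak n$, which proves the claim.

Choose stirring maps $b$ and $c$ isotopic to $S$ and $T$. By the claim, $b^{-1}S$ and $c^{-1}T$ are central modulo $\mathcal N$. Therefore

$$A_0=ST^{-1}S^{-1}T\in bc^{-1}b^{-1}c\,\mathcal N\subset G .\qquad∎$$

*Proof of Theorem 1.* Take $A=A_0^N$ from Proposition 1. By Proposition 2, $A\in G$, so the open set $\mathcal UA$ contains a stirring map. Parametrise its loop as a smooth protocol $q^*$ of period 1.

Let $q$ be uniformly $C^1$-close to $q^*$, and let $\tau_n$ be the transport along the short segment from $q^0$ to $q(n)$. Transport depends continuously on the path, in the $C^\infty$ topology. So for $\varepsilon$ small, every stirring map $\tau_n^{-1}\Phi_n\Phi_{n-1}^{-1}\tau_{n-1}$ lies in $\mathcal UA$. Hence

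$$\tau_n^{-1}\Phi_n\tau_0=h_nA\cdots h_1A,\qquad h_i\in\mathcal U,$$

and this identity lifts to $\mathbb T^2$ with the $h_i$ tame.

For $n\le t<n+1$, the maps $\tau_0$ and $\Phi_t\Phi_n^{-1}\tau_n$ are uniformly bounded in $C^1$. Compose $f$ and $g$ with these maps respectively, and lift to the torus. If $f$ and $g$ have $C^1$ norm 1, the lifts are bounded and have gradient at most $C/r$.

Cutting the lifts off in a $\sigma$-neighbourhood of $\Sigma$ changes the correlation by at most $C\sigma^2$, and leaves Lipschitz norms at most $C/\sigma$. By Proposition 1 the left side of (1) is at most $C(\sigma^2+\sigma^{-2}2^{-n})$. Taking $\sigma=2^{-n/4}$ proves (1).

If $q$ has period 1, then $\Phi_1$ is conjugate to the quotient by $\pm$ of a map $hA$ with $h$ tame. It has the same Lyapunov exponents, and it is Bernoulli because factors of Bernoulli systems are Bernoulli [Orn70]. Finally, replace $q^*$ by a $C^1$-close trigonometric polynomial and decrease $\varepsilon$. ∎

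## 6 Final Remarks

The flows of Theorem 1 are smooth and periodic, obey the equations of motion, and mix exponentially without fine tuning. The rods play two roles. Their braiding allows a hyperbolic period map, and their boundaries keep the separatrices of the blown-up fixed points from splitting.

For this reason the theorem does not provide a smooth time-periodic exponential mixer on the torus itself. To our knowledge that problem remains open, as does the corresponding problem with one or two rods, where no pseudo-Anosov braid is available.

Slip at the boundary is also essential. Near a no-slip wall, a layer of width of order $1/n$ stays within a comparable distance of the wall for $n$ periods, so exponential mixing is impossible. Whether periodic rod stirring of a Stokes flow can be ergodic needs a different argument.

The proof requires thin rods. It gives neither an explicit protocol nor a useful bound on the distance the rods travel in one period. Since the mixing protocols form an open set, a numerical search for a short one may be feasible.

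Finally, the background vorticity is zero, so vorticity in the linearised Euler equations is transported passively. By (1) it converges weakly to its mean at an exponential rate. It would be interesting to know whether small vorticity behaves in the same way under the nonlinear equations.

## 7 Appendix

### 7.1 A boundary value problem

For a smooth function $g$ on $\partial\Omega_q$, let $\mathcal Eg$ be the harmonic function which has zero flux through each $\Gamma_k$ and differs from $g$ by a constant on each $\Gamma_k$. It is unique up to an additive constant. For real $g$,

$$\operatorname{osc}_{\Omega_q}\mathcal Eg\le\sum_k\operatorname{osc}_{\Gamma_k}g. \tag{9}$$

To see this, note that the union of the intervals $\mathcal Eg(\Gamma_k)$ is connected. Otherwise a regular level set would separate some boundary circles from the others and carry non-zero flux. The maximum principle then gives (9).

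Write $O^*(\eta)$ for a function which, modulo constants, has $m$-th derivatives bounded by $C_m\eta\,d^{-m}$ for all $m\geq 0$, where $d=\min_k|z-q_k|$. Use the same notation for functions on the rod boundaries. By (9) and rescaled elliptic estimates, data which are $O^*(\eta)$ on the rods and constant on the wall have $\mathcal Eg=O^*(\eta)$.

Suppose that $g=O^*(\eta)$ on one rod and vanishes on the other circles. Let $E$ be its bounded harmonic extension to the exterior of that rod, shifted to vanish at infinity. Let $E^\sharp$ be the harmonic function in $\mathbb D$ equal to $-E$ on the wall.

At a fixed distance from the rod, $E$ is $O(\eta a)$ with all its derivatives. The same bound holds for $E^\sharp$ throughout $\overline{\mathbb D}$. So $E+E^\sharp$ meets the boundary conditions up to errors $O^*(\eta a^2)$ on the rods, and

$$\mathcal Eg=E+E^\sharp+O^*(\eta a^2). \tag{10}$$

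### 7.2 Proof of Lemma 3

The velocity potentials are single valued, so the stream functions have zero fluxes. Thus $\Psi=\mathcal Eg$, with $g=-\bar z$ on $\Gamma_j$ and $g=0$ elsewhere. Here $\eta=a$, $E=-a^2/(z-p)$ and $E^\sharp=a^2\bar z/(1-p\bar z)$. By (10),

$$\Psi=a^2D_p+O^*(a^3). \tag{11}$$

This proves (a), and the statements about $\Psi$ in (b) and (c).

Put $J=\{\psi_1,\psi_2\}=|\Psi_z|^2-|\Psi_{\bar z}|^2$. The other terms in (6) are harmonic with zero fluxes. Also $R$ is constant on each boundary circle, because $X_R$ is tangent to the boundary. Hence

$$R=J-\mathcal E(J|_{\partial\Omega_q}).$$

On $\Gamma_k$ with $k\ne j$, the function $\Psi$ is constant, so its Jacobian $J$ vanishes. On $\Gamma_j$ it is $\Psi+\bar z$ that is constant. This gives $|\Psi_z|^2=|\Psi_{\bar z}+1|^2$, that is,

$$J=1+2\operatorname{Re}\Psi_{\bar z}\quad\text{on }\Gamma_j .$$

To evaluate this we refine (11), applying (10) with $\eta=a^3$ to the boundary error of $a^2D_p$ on each rod. On $\Gamma_j$ that error is $-a^2\bar z/(1-p\bar z)$ up to a constant. It is antiholomorphic inside the rod, so its exterior extension is holomorphic and does not contribute to $\Psi_{\bar z}$. Near $\Gamma_j$ the other correction terms are $O(a^4)$ with all their derivatives, and the remainder is $O^*(a^5)$. Therefore $\Psi_{\bar z}=a^2(1-p\bar z)^{-2}+O^*(a^4)$ on $\Gamma_j$. Expanding about $z=p$,

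$$J=\text{const}+\operatorname{Re}(\mu\bar z)+O^*(a^4)\quad\text{on }\Gamma_j,\qquad \mu=\frac{4a^2p}{(1-|p|^2)^3}.$$

It follows that $R=J+\operatorname{Re}(\mu\Psi)+R'$, where $R'=O^*(a^4)$. By (10), $R'$ is $O(a^5)$ with all its derivatives at a fixed distance from the rods. Substituting (11) gives the statements about $R$ in (b) and (c). ∎

## References

[AC09] A. Agrachev, M. Caponigro. Controllability on the group of diffeomorphisms. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 26 (2009).

[AK26] A. Agrachev, B. Kazandjian. Approximate controllability on the group of volume-preserving diffeomorphisms. arXiv:2601.16939.

[Are84] H. Aref. Stirring by chaotic advection. *J. Fluid Mech.* 143 (1984).

[Ban74] A. Banyaga. Formes-volume sur les variétés à bord. *Enseign. Math.* 20 (1974).

[BAS00] P. Boyland, H. Aref, M. Stremler. Topological fluid mechanics of stirring. *J. Fluid Mech.* 403 (2000).

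[BCG23] A. Blumenthal, M. Coti Zelati, R. Gvalani. Exponential mixing for random dynamical systems and an example of Pierrehumbert. *Ann. Probab.* 51 (2023).

[Boy05] P. Boyland. Dynamics of two-dimensional time-periodic Euler fluid flows. *Topology Appl.* 152 (2005).

[BT19] P. Berger, D. Turaev. On Herman's positive entropy conjecture. *Adv. Math.* 349 (2019).

[DL08] M. Demers, C. Liverani. Stability of statistical properties in two-dimensional piecewise hyperbolic maps. *Trans. Amer. Math. Soc.* 360 (2008).

[ELM25] T. Elgindi, K. Liss, J. Mattingly. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\mathbb T^2$. *Duke Math. J.* 174 (2025).

[FCB03] M. Finn, S. Cox, H. Byrne. Topological chaos in inviscid and viscous mixers. *J. Fluid Mech.* 493 (2003).

[FM12] B. Farb, D. Margalit. *A Primer on Mapping Class Groups.* Princeton University Press, 2012.

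[GH10] O. Glass, T. Horsin. Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches. *J. Math. Pures Appl.* 93 (2010).

[JZ26] N. Jiang, W. Zhang. A smooth autonomous flow with exponential mixing on the three-torus. arXiv:2610.15717.

[Kat79] A. Katok. Bernoulli diffeomorphisms on surfaces. *Ann. of Math.* 110 (1979).

[KS86] A. Katok, J.-M. Strelcyn. *Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities.* Lecture Notes in Math. 1222, Springer, 1986.

[LM26] K. Liss, J. Mattingly. The Batchelor spectrum for a deterministically driven passive scalar. arXiv:2603.08904.

[MSW21a] J. Myers Hill, R. Sturman, M. C. T. Wilson. A continuous family of non-monotonic toral mixing maps. arXiv:2112.07346.

[MSW21b] J. Myers Hill, R. Sturman, M. C. T. Wilson. Exponential mixing by orthogonal non-monotonic shears. arXiv:2112.05463.

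[Orn70] D. Ornstein. Factors of Bernoulli shifts are Bernoulli shifts. *Adv. Math.* 5 (1970).

[Prz82] F. Przytycki. Examples of conservative diffeomorphisms of the two-dimensional torus with coexistence of elliptic and stochastic behaviour. *Ergodic Theory Dynam. Systems* 2 (1982).

[PSS20] Ya. Pesin, S. Senti, F. Shahidi. Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous. Preprint, 2020.
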